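\documentclass{amsart}
\usepackage{amssymb,esint}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathcal{H}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The quasiconvex Neumann problem]{Regular boundary points in the Neumann problem for quasiconvex variational integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that minimizers of vectorial variational integrals of $p$-growth, $1<p<\infty$, are regular at almost every point of the boundary portion that carries the natural boundary condition, provided the integrand is strongly quasiconvex at the boundary in the sense of Ball and Marsden. The coefficients and the unit normal need only be H\"older continuous, with any exponent. This settles, for natural boundary conditions, the problem of the existence of regular boundary points for quasiconvex minimizers. For Lipschitz minimizers the boundary singular set has, locally, dimension less than $n-1$. The proof rests on a nonlinear one sided Rellich inequality and uses no higher differentiability of the minimizer.
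\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We will prove that minimizers of nonconvex variational integrals are regular at almost every point of the part of the boundary where their values are left free. The integrals have the form
\begin{equation}\label{eq:F}
\mathcal F(u)=\int_\Omega F(x,u,\nabla u)\,dx-\int_\Gamma g\cdot u\,d\HH^{n-1},
\qquad u\in W^{1,p}(\Omega;\R^N).
\end{equation}
Throughout, $n\ge2$, $N\ge1$, $1<p<\infty$ and $0<\alpha\le1$. The set $\Omega\subset\R^n$ is bounded and open, and $\Gamma$ is a relatively open part of $\partial\Omega$ near each point of which $\Omega$ is the region above a $C^{1,\alpha}$ graph. The outer unit normal is $\nu$, and $g\in C^{0,\alpha}(\Gamma;\R^N)$. The integrand $F(x,y,\xi)$ is twice differentiable in $\xi\in\R^{N\times n}$, the derivative $F_{\xi\xi}$ is continuous on $\overline\Omega\times\R^N\times\R^{N\times n}$, and
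\begin{gather}
\label{eq:growth}
\Lambda^{-1}|\xi|^p-\Lambda\le F(x,y,\xi)\le\Lambda(1+|\xi|)^p,
\qquad |F_{\xi\xi}(x,y,\xi)|\le\Lambda(1+|\xi|)^{p-2},
\\
\label{eq:holder}
|F(x,y,\xi)-F(\tilde x,\tilde y,\xi)|\le\Lambda\min(1,|x-\tilde x|+|y-\tilde y|)^\alpha(1+|\xi|)^p.
\end{gather}

We call $u$ a \emph{minimizer} if each point of $\Gamma$ has a neighborhood in $\R^n$ such that $\mathcal F(u)\le\mathcal F(u+\varphi)$ for all $\varphi\in W^{1,p}(\R^n;\R^N)$ compactly supported in that neighborhood, the integrals being taken over $\supp\varphi$. The variations need not vanish on~$\Gamma$, so $u$ formally satisfies the natural, or Neumann, condition $F_\xi(x,u,\nabla u)\nu=g$. A point of $\Gamma$ is \emph{regular} if $\nabla u$ is H\"older continuous in a neighborhood of it relative to~$\overline\Omega$. The remaining points of $\Gamma$ form a relatively closed set~$\Sigma$.

For strongly quasiconvex $F$, partial regularity theory confines the interior singularities to a set of Lebesgue measure zero. A conclusion of this kind is empty on~$\Gamma$, which has Lebesgue measure zero itself. For convex integrands one overcomes this by proving that $\nabla u$ has more than half a derivative. No estimate of that strength is available under quasiconvexity, and it has been an open problem whether any regular boundary point must exist.

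The form of quasiconvexity appropriate to $\Gamma$ was found by Ball and Marsden~\cite{BM84}. Let $x\in\Gamma$, $y\in\R^N$ and $A\in\R^{N\times n}$. We say that the triple $(x,y,A)$ is \emph{admissible} if $F_\xi(x,y,A)\nu(x)=g(x)$. We say that it is \emph{stable} if there is a $\lambda>0$, which may depend on the triple, such that
\begin{multline}\label{eq:BM}
\int_{\{z\cdot\nu(x)<0\}}\bigl[F(x,y,A+\nabla\varphi(z))-F(x,y,A)-F_\xi(x,y,A)\cdot\nabla\varphi(z)\bigr]\,dz
\\\ge\lambda\int_{\{z\cdot\nu(x)<0\}}V(\nabla\varphi(z))\,dz
\end{multline}
for all $\varphi\in C_0^\infty(\R^n;\R^N)$. Here $V(\xi)=(1+|\xi|^2)^{p/2}-1$. The integrand is \emph{strongly quasiconvex at the boundary} if every admissible triple is stable. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $F$ satisfy \eqref{eq:growth} and~\eqref{eq:holder} and be strongly quasiconvex at the boundary. Then $\HH^{n-1}(\Sigma)=0$ for every minimizer of~\eqref{eq:F}.
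\end{thm}

We will derive this from a pointwise statement, in which $F$ is not required to have any global convexity property.

\begin{thm}\label{thm:pointwise}
Let $F$ satisfy \eqref{eq:growth} and~\eqref{eq:holder}, and let $u$ be a minimizer. Then the trace of $u$ lies in $W^{1,p}_{loc}(\Gamma)$. Moreover, the following holds for $\HH^{n-1}$-almost every $x\in\Gamma$: if the tangential derivative $\nabla_\Gamma u(x)$ extends to a matrix $A$ such that $(x,u(x),A)$ is admissible and stable, then $x$ is regular.
\end{thm}

An admissible extension always exists. The stability assumption is necessary up to its strictness: by~\cite{BM84}, if $x$ is regular then $(x,u(x),\nabla u(x))$ is admissible and satisfies \eqref{eq:BM} with $\lambda=0$.

For Lipschitz minimizers the singular set is smaller still.

\begin{thm}\label{thm:dimension}
In the setting of Theorem~\ref{thm:main}, suppose that $u$ is Lipschitz. Then $\Sigma\cap K$ has Hausdorff dimension less than $n-1$ for every compact $K\subset\Gamma$.
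\end{thm}

We record two consequences of Theorem~\ref{thm:pointwise}. The first shows that for isotropic integrands the usual interior hypothesis is enough. We call $F$ \emph{strongly quasiconvex} if every triple satisfies \eqref{eq:BM} with the half-space replaced by~$\R^n$.

\begin{cor}\label{cor:isotropic}
Let $g=0$. Let $F$ satisfy \eqref{eq:growth} and~\eqref{eq:holder}, be strongly quasiconvex, and satisfy $F(x,y,\xi Q)=F(x,y,\xi)$ for all $Q\in O(n)$. Then $\HH^{n-1}(\Sigma)=0$ for every minimizer.
\end{cor}

An example is $(1+|\xi|^2)^n+M(\det\xi)^2$, with $N=n$ and any $M>0$. The second consequence concerns the traction-free surface of an elastic body. It assumes no quasiconvexity, and no smallness of the strain inside the body.

\begin{cor}\label{cor:elastic}
Let $N=n$, $p\ge2$ and $g=0$. Let $F=W(\xi)$ satisfy~\eqref{eq:growth}, vanish on $SO(n)$, and satisfy $W(\xi)\ge c\dist(\xi,SO(n))^2$ for some $c>0$. There is a $\delta>0$, depending only on~$W$, such that every minimizer is regular at almost every $x\in\Gamma$ at which $\nabla_\Gamma u(x)$ is within $\delta$ of a linear isometry.
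\end{cor}

We make no assertion about Dirichlet boundary conditions, since our comparison maps change the trace of~$u$. Note also that \eqref{eq:growth} excludes energies that blow up as $\det\xi\to0$.

Let us review what was known. Interior partial regularity under strong quasiconvexity is due to Evans~\cite{Eva86}. It was extended to integrands depending on $(x,u)$ in \cite{GM86,AF87}, to $1<p<2$ in~\cite{CFM98}, and to integrands that are quasiconvex only near a given matrix in~\cite{AF89}. Kristensen and Mingione \cite{KM07} showed that the interior singular set of a Lipschitz minimizer has dimension less than~$n$. De~Filippis, Kristensen, Mingione and Strong \cite{DKMS26} recently removed the Lipschitz assumption. A bound by a number less than $n$ does not exclude a hypersurface. Singularities do occur, even for smooth strongly polyconvex integrands in the plane~\cite{GT26}.

For Dirichlet data, regular boundary points of quasiconvex minimizers are characterized by smallness of an excess; see \cite{Kro05,Bec11,Cam17}. These results leave open whether the excess is small anywhere on the boundary; the problem is discussed in the introductions of \cite{OSS21} and~\cite{IK23}. Regular boundary points are known to exist under special structure~\cite{JM83}, for monotone systems whose coefficients have H\"older exponent greater than $1/2$~\cite{DKM07}, and for strongly convex integrals with sufficiently large H\"older exponents~\cite{KM10}.

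For Neumann data the closest work is that of Irving and Koch~\cite{IK23}. They prove that almost every boundary point is regular for convex radial integrands $F_0(x,|\xi|)$ on $C^{1,1}$ domains, under conditions that include $\alpha>1/2$. They allow $(p,q)$-growth, which we do not. Every triple is stable if $F_{\xi\xi}\ge c(1+|\xi|)^{p-2}$, so in the class \eqref{eq:growth} Theorem~\ref{thm:main} removes the radial structure and the restriction on $\alpha$ for convex integrands too. For nonconvex integrands, strong forms of the Ball--Marsden condition appear in sufficiency theorems for strong local minimizers \cite{GrM09,Cam17}, where the extremal is assumed to be $C^1$ up to~$\Gamma$. We know of no earlier result that produces a regular boundary point for arbitrary minimizers from a quasiconvexity hypothesis.

Our proof has three parts. The first is a Rellich inequality. For linear self-adjoint equations, differentiating the energy in a direction transverse to the boundary bounds the boundary gradient by the Neumann data; see Jerison and Kenig~\cite{JK81}, and Barton, Hofmann and Mayboroda \cite{BHM18} for a one sided version for operators of any order. We prove a nonlinear counterpart by pushing a thin layer of the graph of $u$ out of the domain. Comparison with translates near a boundary was used for convex problems by Savar\'e~\cite{Sav98}, and inner variations were combined with quasiconvexity, to prove uniqueness, in \cite{KS84,Tah03}. The inequality shows that the trace of $u$ is asymptotically affine at almost every point. The second part is a small excess criterion on~$\Gamma$, proved by the blow-up method of \cite{Eva86,AF89}.

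The third part connects the first two and is the main point. Suppose that the trace of $u$ is that of $Ax$, and extend $u-Ax$ by zero across the boundary. Push the graph outward by~$h$. The part that stays inside cannot have less energy than before, by minimality. The part that leaves is a test function for \eqref{eq:BM} in the \emph{opposite} half-space, where \eqref{eq:BM} also holds because $\varphi(z)\mapsto-\varphi(-z)$ preserves the values of the gradient. Pushing inward as well cancels the first order change in the total energy. Hence the layer of thickness $h$ has excess energy $O(h^2)$, which is small compared with its volume.

The paper is organized as follows. Section~\ref{sec:dfn} fixes notation and flattens the boundary, and Section~\ref{sec:known} lists the results that we quote. Section~\ref{sec:more} contains three preparatory lemmas. The three parts of the argument occupy Sections \ref{sec:rellich}, \ref{sec:small} and~\ref{sec:affine}, and the results stated above are proved in Section~\ref{sec:proofs}.

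\section{Definitions}\label{sec:dfn}

\subsection{Notation}
We write $x=(x',t)\in\R^{n-1}\times\R$, $e=(0,\dots,0,1)$ and $\R^n_\pm=\{\pm t>0\}$, and identify $\partial\R^n_+$ with $\R^{n-1}$. For the ball $B_r(z)$ we set
\[D_r(z)=B_r(z)\cap\R^n_+,\qquad \Delta_r(z)=B_r(z)\cap\partial\R^n_+,\qquad u_{z,r}=\fint_{D_r(z)}u,\]
and we omit the center of these sets when it is~$0$. We apply $V$ to scalars, vectors and matrices alike. It is convex and comparable to $|\xi|^2(1+|\xi|)^{p-2}$, and for $s\ge1$
\begin{equation}\label{eq:V}
V(s\xi)\le Cs^{p+2}V(\xi),\qquad V(\xi+\zeta)+|V'(\xi)||\zeta|\le C\bigl(V(\xi)+V(\zeta)\bigr).
\end{equation}

Let $\omega=\min(1,|x-\tilde x|+|y-\tilde y|)^\alpha$. Taylor's formula in~$\xi$, with steps of length $\frac12(1+|\xi|)$ and $\frac12\omega^{1/2}(1+|\xi|)$ respectively, shows that \eqref{eq:growth} and \eqref{eq:holder} imply
\begin{equation}\label{eq:Fxi}
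|F_\xi|\le C(1+|\xi|)^{p-1},\quad
|F_\xi(x,y,\xi)-F_\xi(\tilde x,\tilde y,\xi)|\le C\omega^{1/2}(1+|\xi|)^{p-1}.
\end{equation}

\subsection{The problem in a half-ball}\label{sec:flat}
All of our assertions are local. After a rigid motion, $\Omega$ is given near $0\in\Gamma$ by $t>\gamma(x')$, with $\gamma\in C^{1,\alpha}$. Let $\Psi(x)=(x',t+\gamma(x'))$, so that $\det\nabla\Psi=1$, and let
\[f(x,y,\xi)=F\bigl(\Psi(x),y,\xi\nabla\Psi(x)^{-1}\bigr)+\sqrt{1+|\nabla\gamma(x')|^2}\;g(\Psi(x',0))\cdot\xi e+C_*\]
for $t\ge0$, with $C_*$ a large constant. Extend $f$ evenly in~$t$. For a small $R\le1$, the integrand $f$ satisfies \eqref{eq:growth}, \eqref{eq:holder} and \eqref{eq:Fxi} for $x\in B_R$, with new constants, $f_{\xi\xi}$ is continuous, and $f\ge\Lambda^{-1}(1+|\xi|)^p$.

From now on we write $u$ for $u\circ\Psi$. Because $\int_0^\infty\partial_t\varphi\,dt=-\varphi(x',0)$, the middle term in $f$ accounts for the surface integral in~\eqref{eq:F}. Thus, if $R$ is small enough,
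\begin{equation}\label{eq:min}
\int_{D_R}f(x,u,\nabla u)\le\int_{D_R}f(x,u+\varphi,\nabla u+\nabla\varphi)
\end{equation}
for all $\varphi\in W^{1,p}(D_R)$ that vanish outside a compact subset of~$B_R$. We work in this setting until the proofs of the corollaries. Constants may depend on $n$, $N$, $p$, $\alpha$ and~$\Lambda$ without mention.

For a triple $P=(z,y,A)\in B_R\times\R^N\times\R^{N\times n}$ define
\[G_P(\xi)=f(z,y,A+\xi)-f(P)-f_\xi(P)\cdot\xi.\]
We call $P$ \emph{admissible} if $z\in\Delta_R$ and $f_\xi(P)e=0$. We call $P$ \emph{stable} if, for some $\lambda>0$,
\begin{equation}\label{eq:stable}
\int_{\R^n_+}G_P(\nabla\varphi)\ge\lambda\int_{\R^n_+}V(\nabla\varphi)\quad\text{for all }\varphi\in C_0^\infty(\R^n).
\end{equation}
For $z\in\Delta_R$, the triple $(z,y,A\nabla\Psi(z))$ is admissible, or stable, exactly when $(\Psi(z),y,A)$ is so in the sense of the introduction. Indeed, $\nabla\Psi^{-T}e=-\sqrt{1+|\nabla\gamma|^2}\,\nu$, and the linear map $\nabla\Psi(z)$ carries $\R^n_+$ onto the half-space in~\eqref{eq:BM}.

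A ball $B_r(z)\subset B_R$ is a \emph{boundary ball} if $z\in\Delta_R$, and an \emph{interior ball} if $B_r(z)\subset D_R$. We set
\[\begin{array}{lll}
O=D_1,&\tau(z,r,A)=f_\xi(z,u_{z,r},A)e&\text{for a boundary ball},\\
O=B_1,&\tau(z,r,A)=0&\text{for an interior ball},
\end{array}\]
and $O_s=O\cap B_s$. In both cases $D_r(z)=z+rO$.

\section{Known results}\label{sec:known}

We begin with higher integrability of quasi-minima; see \cite{GG84} or \cite[Chapter~6]{Giu03}.

\begin{lem}\label{lem:gehring}
Let $v\in W^{1,p}(B_R)$, and suppose that
\[\int_{\supp\varphi}(1+|\nabla v|)^p\le\Lambda^2\int_{\supp\varphi}(1+|\nabla v+\nabla\varphi|)^p\]
for all compactly supported $\varphi\in W^{1,p}(B_R)$. Then there is a $q>p$ such that, whenever $B_r(z)\subset B_R$,
\[\biggl(\fint_{B_{r/2}(z)}(1+|\nabla v|)^q\biggr)^{1/q}\le C\biggl(\fint_{B_r(z)}(1+|\nabla v|)^p\biggr)^{1/p}.\]
\end{lem}

The even extension of $u$ satisfies the hypothesis, as we see by applying \eqref{eq:min} in each half of~$B_R$. We fix the resulting exponent~$q$ and put $\sigma=\alpha(1-p/q)$.

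Next is the iteration lemma \cite[Lemma~6.1]{Giu03}.

\begin{lem}\label{lem:iteration}
Let $Y\ge0$ be bounded on $[\theta,2\theta]$, and let $0<\vartheta<1$ and $b\ge0$. If $Y(s)\le\vartheta Y(s')+b\,(\theta/(s'-s))^{p+2}$ whenever $\theta\le s<s'\le2\theta$, then $Y(\theta)\le C(p,\vartheta)\,b$.
\end{lem}

Finally, we need regularity for coercive systems with constant coefficients. It follows from tangential difference quotients; see also~\cite{ADN64}.

\begin{lem}\label{lem:linear}
Let $L$ be a symmetric linear map of $\R^{N\times n}$ with $\int_{\R^n_+}L\nabla\psi\cdot\nabla\psi\ge\lambda\int_{\R^n_+}|\nabla\psi|^2$ for all $\psi\in C_0^\infty(\R^n)$. Let $O$ be $D_1$ or $B_1$, let $\tau\in\R^N$, and let $v\in W^{1,2}(O)$ satisfy
\begin{equation}\label{eq:linear}
\int_O L\nabla v\cdot\nabla\psi+\tau\cdot\partial_t\psi=0\quad\text{for all }\psi\in C_0^\infty(B_{1/2}).
\end{equation}
Then $\|v\|_{C^2(\overline{O_{1/4}})}\le C(\lambda,|L|)(\|v\|_{W^{1,2}(O)}+|\tau|)$. If $O=D_1$, then $(L\nabla v(0))e+\tau=0$.
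\end{lem}

\section{More on the integrand and on comparison maps}\label{sec:more}

\subsection{Stable triples}

\begin{lem}\label{lem:G}
The functions $G_P$ have the following properties.
\begin{enumerate}
\item Locally uniformly in~$P$, we have $|G_P(\xi)|+|\xi||G_P'(\xi)|\le CV(\xi)$ and $|G_P''(\xi)|\le C(1+|\xi|)^{p-2}$.
\item $\sup_{\xi\ne0}|G_P(\xi)-G_{P_0}(\xi)|/V(\xi)\to0$ as $P\to P_0$. In particular, all triples near a stable triple are stable with a common constant.
\item If $P$ is stable, then $\int_{\R^n_\pm}G_P(\nabla\varphi)\ge\lambda\int_{\R^n_\pm}V(\nabla\varphi)$, for either sign and all $\varphi\in W^{1,p}(\R^n_\pm)$ with bounded support.
\end{enumerate}
\end{lem}

\begin{proof}
For bounded $A$, the quantities $1+|A+\xi|$ and $1+|\xi|$ are comparable. This gives the bound on $G_P''$, and the rest of (1) follows by integration from $G_P(0)=0$ and $G'_P(0)=0$. For (2), use the continuity of $f_{\xi\xi}$ when $|\xi|\le1$. When $|\xi|\ge1$, use \eqref{eq:holder}, \eqref{eq:Fxi} and the bound $(1+|\xi|)^p\le CV(\xi)$.

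In $\R^n_+$, part (3) follows from \eqref{eq:stable} by density. If $\varphi$ is defined in $\R^n_-$, apply that case to $\psi(x)=-\varphi(-x)$, for which $\nabla\psi(x)=(\nabla\varphi)(-x)$.
\end{proof}

By translation, the inequality in (3) also holds over $\R^n$ for compactly supported~$\varphi$.

\subsection{Freezing the coefficients}

\begin{lem}\label{lem:freeze}
Let $B_r(z)$ be a boundary or interior ball with $\fint_{D_r(z)}(1+|\nabla u|)^p\le M$. Let $|a|\le M$ and $|A|\le M$, and put
\begin{equation}\label{eq:w}
w(x)=\frac{u(z+rx)-u_{z,r}}{r}-a-Ax,\qquad P=(z,u_{z,r},A),\qquad\tau=\tau(z,r,A).
\end{equation}
Then $\|w\|_{W^{1,q}(O_{1/2})}\le C_M$. If $\varphi\in W^{1,q}(O)$ vanishes outside $B_{1/2}$, then
\begin{equation}\label{eq:freeze}
\int_OG_P(\nabla w)\le\int_OG_P(\nabla w+\nabla\varphi)+\int_O\tau\cdot\partial_t\varphi+C_Mr^\sigma(1+\|\nabla\varphi\|_{L^q})^{p+1}.
\end{equation}
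\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{lem:gehring} and the Poincar\'e inequality. Let $U=w+a+Ax$. Let $v$ be $U$ or $U+\varphi$, and let $\omega=\min(1,r(1+|v|))^\alpha$. Since $\omega\le1$, we have $\omega^{q/(q-p)}\le r^\alpha(1+|v|)$. By \eqref{eq:holder} and the inequalities of H\"older and Poincar\'e,
\begin{multline*}
\int_{O_{1/2}}|f(z+rx,u_{z,r}+rv,\nabla v)-f(z,u_{z,r},\nabla v)|
\\\le C\biggl(r^\alpha\int_{O_{1/2}}(1+|v|)\biggr)^{1-p/q}\|1+|\nabla v|\|_{L^q(O_{1/2})}^p
\le C_Mr^\sigma(1+\|\nabla\varphi\|_{L^q})^{p+1}.
\end{multline*}
Thus, up to an error of this size, \eqref{eq:min} gives $\int_Of(z,u_{z,r},\nabla U)\le\int_Of(z,u_{z,r},\nabla U+\nabla\varphi)$. This is \eqref{eq:freeze}, because $\int_Of_\xi(P)\cdot\nabla\varphi=\int_O\tau\cdot\partial_t\varphi$.
\end{proof}

\subsection{Vertical deformations}
If $\eta\in C_0^\infty(\R^n;\R)$ and $|\nabla\eta|\le1/2$, let
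\[\Phi_\eta(x)=x-\eta(x)e.\]
This is a diffeomorphism of $\R^n$. It maps each vertical line increasingly onto itself and is the identity outside $\supp\eta$. For a function $J$ on $\R^{N\times n}$ and a vector $a\in\R^n$ with $|a|\le1/2$, write
\[J[\xi,a]=(1-a\cdot e)\,J\bigl(\xi(I-e\otimes a)^{-1}\bigr),\qquad T_J(\xi)=J'(\xi)^T\xi e-J(\xi)e.\]

\begin{lem}\label{lem:deform}
Suppose that $J\in C^2$ and $|J^{(j)}(\xi)|\le M(1+|\xi|)^{p-j}$ for $j=0,1,2$. If $S$ is a bounded open set and $v\in W^{1,p}(S)$, then
\[\int_{\Phi_\eta(S)}J\bigl(\nabla(v\circ\Phi_\eta^{-1})\bigr)=\int_SJ[\nabla v,\nabla\eta].\]
Moreover, $|J[\xi,a]-J(\xi)-T_J(\xi)\cdot a|\le CM|a|^2(1+|\xi|)^p$.
\end{lem}

\begin{proof}
The identity is a change of variables, as $\nabla\Phi_\eta=I-e\otimes\nabla\eta$ has determinant $1-\partial_t\eta$. The norm of $\xi(I-e\otimes a)^{-1}$ is comparable to $|\xi|$. Hence the second derivatives of $a\mapsto J[\xi,a]$ are bounded by $CM(1+|\xi|)^p$. Its gradient at $a=0$ is $T_J(\xi)$.
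\end{proof}

\section{The Rellich inequality and the trace of a minimizer}\label{sec:rellich}

This section uses no stability assumption. Let $d\mu=(1+|\nabla u|)^p\,dx$ on~$D_R$. For compact $K\subset\Delta_R$ and small $h>0$, let
\[m_K(h)=h^{-1}\mu(K\times(0,h)).\]

\begin{thm}\label{thm:rellich}
For each compact $K\subset\Delta_R$, $m_K(h)$ remains bounded as $h\to0$. The trace $u_0$ of $u$ lies in $W^{1,p}_{loc}(\Delta_R)$, and
\begin{equation}\label{eq:liminf}
\liminf_{r\to0}\fint_{D_r(z)}(1+|\nabla u|)^p<\infty\quad\text{for almost every }z\in\Delta_R.
\end{equation}
\end{thm}

\begin{proof}
Let $\eta\in C_0^\infty(B_R)$ satisfy $|\nabla\eta|\le1/2$ everywhere and $\eta\ge0$ on~$\Delta_R$. Then $\Phi_\eta^{-1}(D_R)=D_R\setminus S$, where $S=\{x:0<t\le\eta(x)\}$. So $u\circ\Phi_\eta^{-1}$ is defined on all of $D_R$ and is a competitor in~\eqref{eq:min}. Its energy is $\int_{D_R\setminus S}f_\eta$, where
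\[f_\eta(x)=f(\Phi_\eta(x),u(x),\,\cdot\,)[\nabla u(x),\nabla\eta(x)]\ge c(1+|\nabla u(x)|)^p.\]
Therefore $\int_Sf_\eta\le\int_{D_R}(f_\eta-f(x,u,\nabla u))$. Let $T(x)=T_{f(x,u(x),\cdot)}(\nabla u(x))$, which is integrable. By \eqref{eq:holder} and Lemma~\ref{lem:deform},
\begin{equation}\label{eq:rellich}
c\,\mu(S)\le\int_{D_R}T\cdot\nabla\eta+C\int_{D_R}\bigl(|\nabla\eta|^2+|\eta|^\alpha\bigr)\,d\mu.
\end{equation}

Fix $\zeta\in C_0^\infty(\Delta_R)$ and $\chi\in C_0^\infty(-1,1)$, with values in $[0,1]$, such that $\zeta=1$ on $K$ and $\chi=1$ on $[-\frac12,\frac12]$. Let $K'=\supp\zeta$ and $\kappa=\alpha/2$. For $r$ less than a small~$r_0$, set
\[\eta_r(x)=\zeta(x')\chi(t/r),\qquad H(r)=\int_{D_R}T\cdot\nabla\eta_r,\qquad h=r^{1+\kappa}.\]
Apply \eqref{eq:rellich} with $\eta=h\eta_r$, for which $S\supset K\times(0,h)$. Apply it also with $\eta=\pm h(\eta_r-\eta_{r/2})$, which vanishes on~$\Delta_R$. Dividing by $h$ and using $h/r+rh^{\alpha-1}\le2r^\kappa$, we obtain
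\begin{equation}\label{eq:bootstrap}
c\,m_K(r^{1+\kappa})\le H(r)+Cr^\kappa m_{K'}(r),\qquad|H(r)-H(r/2)|\le Cr^\kappa m_{K'}(r).
\end{equation}

Suppose that $m_{K'}(r)=O(r^{-s})$ for every compact $K'\subset\Delta_R$, where $s>0$ and $s\ne\kappa$. Let $s'=\max(s-\kappa,0)$. As $H$ is bounded on $[r_0/2,r_0]$, summing the second inequality in \eqref{eq:bootstrap} over dyadic scales gives $H(r)=O(r^{-s'})$. Since $h\le r$, the first inequality then gives $m_K(h)=O(h^{-s'})$, for every compact~$K$. The supposition holds for all $s\ge1$ because $\mu$ is finite. Starting from such an $s$ that is not an integer multiple of~$\kappa$, we reach the exponent $0$ in finitely many steps. This proves the first claim.

The averages $h^{-1}\int_0^hu(\,\cdot\,,t)\,dt$ converge to $u_0$ in $L^p_{loc}(\Delta_R)$. By Jensen's inequality and the first claim, their gradients are bounded in $L^p_{loc}(\Delta_R)$. As $p>1$, it follows that $u_0\in W^{1,p}_{loc}(\Delta_R)$. Finally, if $K'$ is a compact neighborhood of~$K$, Fubini's theorem gives $\int_Kr^{-n}\mu(D_r(z))\,dz\le Cm_{K'}(r)$ for small~$r$. Fatou's lemma yields~\eqref{eq:liminf}.
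\end{proof}

\section{Regularity in the case of small excess}\label{sec:small}

The goal of this section is the following criterion.

\begin{thm}\label{thm:small}
Let $P_0=(z_0,y_0,A_0)$ be admissible and stable. There is an $\eps_*>0$ such that, if $z\in\Delta_R$ and
\[r+|z-z_0|+|u_{z,r}-y_0|+\fint_{D_r(z)}V(\nabla u-A_0)\le\eps_*,\]
then $\nabla u$ is H\"older continuous in $\overline{D_{r/4}(z)}$.
\end{thm}

By Lemma~\ref{lem:G}, we may fix $d>0$ so that $B_{3d}(z_0)\subset B_R$ and all triples within distance $2d$ of $P_0$ are stable with the same~$\lambda$. In this section constants may depend on $P_0$, $d$ and~$\lambda$. We start with a Caccioppoli inequality.

\begin{lem}\label{lem:cacc}
In the setting of Lemma~\ref{lem:freeze}, suppose that $|P-P_0|\le2d$, and let $0<\theta\le1/8$. Then
\[\fint_{O_\theta}V(\nabla w)\le C\fint_{O_{2\theta}}V(w/\theta)+C_{M,\theta}(|\tau|^2+r^\sigma),\]
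where $C$ does not depend on~$\theta$.
\end{lem}

\begin{proof}
Let $Y(s)=\int_{O_s}V(\nabla w)$. Let $\theta\le s<s'\le2\theta$ and $\rho=\theta/(s'-s)$. Choose $\eta\in C_0^\infty(B_{s'})$ with $0\le\eta\le1$, $\eta=1$ on $B_s$ and $|\nabla\eta|\le2\rho/\theta$. Put
\[X=Y(s')-Y(s)+\rho^{p+2}\int_{O_{2\theta}}V(w/\theta).\]
On $O_s$ we have $\eta w=w$. So stability, Lemma~\ref{lem:G} and \eqref{eq:V} give
\[\lambda\int_{O_{s'}}V(\nabla(\eta w))\le\int_{O_{s'}}G_P(\nabla(\eta w))\le\int_{O_{s'}}G_P(\nabla w)+CX.\]
For the same reason, $\int_{O_{s'}}G_P(\nabla(w-\eta w))\le CX$. Hence \eqref{eq:freeze} with $\varphi=-\eta w$ gives
\[\int_{O_{s'}}G_P(\nabla w)\le CX+|\tau|\int_{O_{s'}}|\nabla(\eta w)|+C_{M,\theta}\,\rho^{p+2}r^\sigma.\]
Since $\tau$ is bounded, $|\tau||\xi|\le\frac\lambda2V(\xi)+C|\tau|^2$ for all~$\xi$. Therefore
\[Y(s)\le CX+C_{M,\theta}\,\rho^{p+2}(|\tau|^2+r^\sigma).\]
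Add $CY(s)$ to both sides, divide by $1+C$, and apply Lemma~\ref{lem:iteration}.
\end{proof}

For a boundary or interior ball we define the excess
\[E(z,r,A)=\fint_{D_r(z)}V(\nabla u-A)+|\tau(z,r,A)|^2+r^{\sigma/2}.\]

\begin{lem}\label{lem:decay}
There are constants $\theta\in(0,1/8]$, $\eps_0\in(0,1)$ and $C_0$ with the following property. If $B_r(z)$ is a boundary or interior ball, $|(z,u_{z,r},A)-P_0|\le d$ and $E(z,r,A)\le\eps_0$, then there is a matrix $A'$ with
\[|A'-A|\le C_0E(z,r,A)^{1/2},\qquad E(z,\theta r,A')\le\tfrac12E(z,r,A).\]
\end{lem}

\begin{proof}
We will specify $\theta$ and $C_0$ below. If no $\eps_0$ works for these values, there are counterexamples $(z_k,r_k,A_k)$, with balls all of one type, such that $\eps_k^2=E(z_k,r_k,A_k)\to0$. Note that $r_k^\sigma\le\eps_k^4$. Let $\tau_k=\tau(z_k,r_k,A_k)$. After passing to a subsequence,
\[P_k=(z_k,u_{z_k,r_k},A_k)\to P,\qquad\tau_k/\eps_k\to\tau,\qquad|\tau|\le1.\]
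Let $L=f_{\xi\xi}(P)$. Testing \eqref{eq:stable} with $s\varphi$ and letting $s\to0$ shows that $L$ is coercive in the sense of Lemma~\ref{lem:linear}.

Define $w_k$ by \eqref{eq:w}, with $a=a_k$ chosen so that $w_k$ has mean zero on~$O$. Lemma~\ref{lem:freeze} applies with $M$ independent of~$k$. Let $v_k=w_k/\eps_k$ and $V_k(\xi)=\eps_k^{-2}V(\eps_k\xi)$, so that $\fint_OV_k(\nabla v_k)\le1$. The functions $V_k$ are convex and satisfy \eqref{eq:V} uniformly in~$k$.

\emph{Step 1: compactness.}
The sequence $v_k$ is bounded in $W^{1,\min(p,2)}(O)$. We may assume that it converges to some~$v$, weakly in that space and almost everywhere. The sets $S_k=\{x\in O:|\nabla w_k|>\eps_k^{1/2}\}$ have measure at most $C\eps_k$, so $\mathbf 1_{S_k}\nabla v_k\to0$ in~$L^1$. The functions $\mathbf 1_{O\setminus S_k}\nabla v_k$ have $L^2$ norm at most~$C$, and so converge weakly in $L^2$ to~$\nabla v$. Thus $\|v\|_{W^{1,2}(O)}\le C$.

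As $O$ is convex and $v_k$ has mean zero, $|v_k(x)|\le C\int_O|x-y|^{1-n}|\nabla v_k(y)|\,dy$. Jensen's inequality and \eqref{eq:V} give $\int_OV_k(v_k)\le C$. Again by \eqref{eq:V}, the functions $V_k(v_k)$ are bounded in $W^{1,1}(O)\subset L^{n/(n-1)}(O)$, and hence are equi-integrable. Moreover $V_k(\xi)\to\frac p2|\xi|^2$ locally uniformly. By Vitali's theorem, for every affine map~$\ell$,
\begin{equation}\label{eq:vitali}
\fint_{O_{2\theta}}V_k\Bigl(\frac{v_k-\ell}\theta\Bigr)\to\frac p{2\theta^2}\fint_{O_{2\theta}}|v-\ell|^2.
\end{equation}

\emph{Step 2: the limit equation.}
On $S_k$ we have $|G'_{P_k}(\nabla w_k)|\le C\eps_k^{-1/2}V(\nabla w_k)$, so $\eps_k^{-1}\int_{S_k}|G_{P_k}'(\nabla w_k)|\le C\eps_k^{1/2}$. Off $S_k$, continuity of $f_{\xi\xi}$ gives $\eps_k^{-1}G'_{P_k}(\nabla w_k)=(L+o(1))\nabla v_k$ uniformly. Thus $\eps_k^{-1}G'_{P_k}(\nabla w_k)\to L\nabla v$ weakly in $L^1(O)$.

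By Lemma~\ref{lem:G}, if $|\zeta|\le1$ then
\[G_{P_k}(\xi+\zeta)-G_{P_k}(\xi)\le G'_{P_k}(\xi)\cdot\zeta+C(1+V(\xi))|\zeta|^2.\]
Apply \eqref{eq:freeze} with $\varphi=s\eps_k\psi$, where $s\in\R$ and $\psi\in C_0^\infty(B_{1/2})$. Dividing by $\eps_k^2$ and letting $k\to\infty$, we find that
\[0\le s\int_O(L\nabla v\cdot\nabla\psi+\tau\cdot\partial_t\psi)+C_\psi s^2.\]
As $s$ is arbitrary, \eqref{eq:linear} holds. By Lemma~\ref{lem:linear}, $\|v\|_{C^2(\overline{O_{1/4}})}\le C_0$ for a constant $C_0$ independent of $\theta$ and of the sequence. This fixes~$C_0$.

\emph{Step 3: decay.}
Let $\ell(x)=v(0)+\nabla v(0)x$ and $A_k'=A_k+\eps_k\nabla v(0)$, so that $|A_k'-A_k|\le C_0\eps_k$. For boundary balls, the last assertion of Lemma~\ref{lem:linear} gives
\[\tau(z_k,r_k,A_k')=\eps_k\bigl(\tau+(L\nabla v(0))e\bigr)+o(\eps_k)=o(\eps_k).\]
For interior balls the left side is zero. By the Poincar\'e inequality, $|u_{z_k,\theta r_k}-u_{z_k,r_k}|\le C_\theta r_k$. Since $r_k^{\alpha/2}\le\eps_k^2$, the bound \eqref{eq:Fxi} shows that $\tau(z_k,\theta r_k,A_k')=o(\eps_k)$ as well.

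For large~$k$, Lemma~\ref{lem:cacc} applies with the matrix $A_k'$ and the function $\eps_k(v_k-\ell)$. On $O_{2\theta}$ we have $|v-\ell|\le CC_0\theta^2$. Using \eqref{eq:vitali}, we conclude that
\[\limsup_{k\to\infty}\eps_k^{-2}E(z_k,\theta r_k,A_k')\le C_1\theta^2+\theta^{\sigma/2},\]
with $C_1$ independent of $\theta$ and of the sequence. We fix $\theta$ so that the right side is less than~$1/2$. Then $(z_k,r_k,A_k)$ is not a counterexample for large~$k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
For a boundary or interior ball $B_s(x)$, call $(x,s,A)$ \emph{$\delta$-good} if $E(x,s,A)\le\delta^2$ and $|(x,u_{x,s},A)-P_0|\le\delta$. If $\delta$ is small, Lemma~\ref{lem:decay} can be iterated indefinitely from such data. It gives matrices $A^0=A,A^1,A^2,\dots$ such that
\begin{equation}\label{eq:iterate}
E(x,\theta^js,A^j)\le2^{-j}E(x,s,A),\qquad(x,\theta^js,A^j)\text{ is $C\delta$-good}.
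\end{equation}
Indeed, the $j$th step changes the matrix by at most $C_02^{-j/2}\delta$, and changes the mean of $u$ by at most $C\theta^js\le C\theta^j\delta$. These changes have sum at most~$C\delta$.

Let $x=(x',t)\in D_{r/4}(z)$, and put $\bar x=(x',0)$ and $r_j=\theta^jr/2$. Because $f_\xi(P_0)e=0$ and $f_\xi$ is continuous, $(\bar x,r/2,A_0)$ is $\delta$-good if $\eps_*$ is small in terms of~$\delta$. Let $A^j$ be the matrices given by~\eqref{eq:iterate}, and choose $j$ with $r_{j+1}<2t\le r_j$. The interior ball $B_t(x)$ lies in $D_{r_j}(\bar x)$ and has comparable radius. So $(x,t,A^j)$ is $C\delta$-good and $E(x,t,A^j)\le C2^{-j}\delta^2$. If $\delta$ is small enough, we may apply \eqref{eq:iterate} again, starting from $(x,t,A^j)$.

Define $\beta$ by $\theta^{2\beta}=1/2$. For $s\le t$ use the second iteration, and for $t<s\le r/4$ use the first together with the inclusion $D_s(x)\subset D_{2s}(\bar x)$. In both cases
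\[\inf_A\fint_{D_s(x)}V(\nabla u-A)\le C(s/r)^{2\beta}.\]
By Jensen's inequality, $\inf_A\fint_{D_s(x)}|\nabla u-A|\le C(s/r)^\beta$. Campanato's characterization of H\"older continuity \cite[Chapter~2]{Giu03} completes the proof.
\end{proof}

\section{Affine traces and regular boundary points}\label{sec:affine}

Theorem~\ref{thm:rellich} controls the trace of~$u$, whereas Theorem~\ref{thm:small} asks for control of $\nabla u$ in a half-ball. We now pass from the one to the other.

\subsection{Minimizers with nearly affine trace}

\begin{thm}\label{thm:affine}
Let $P=(z,y,A)$ be admissible and stable. Let $z_k\in\Delta_R$, and suppose that $z_k\to z$, $y_k\to y$ and $r_k\to0^+$. Suppose that the functions
\[w_k(x)=\frac{u(z_k+r_kx)-y_k}{r_k}-Ax\]
have gradients bounded in $L^p(D_1)$ and traces tending to zero in $L^1(\Delta_1)$. Then there is a $c>0$ such that, for all large~$k$, the set $\Delta_{r_k}(z_k)$ contains an $(n-1)$-dimensional ball of radius $cr_k$ consisting of regular points.
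\end{thm}

\begin{proof}
By the Poincar\'e inequality with a trace term, $w_k$ is bounded in $W^{1,p}(D_1)$. Thus $|u_{z_k,r_k}-y_k|\le Cr_k$, and $w_k$ has the form \eqref{eq:w} with $M$ independent of~$k$. By Lemma~\ref{lem:freeze}, $w_k$ is bounded in $W^{1,q}(D_{1/2})$. By compactness of the trace map,
\[\delta_k=\|w_k(\,\cdot\,,0)\|_{L^q(\Delta_{1/2})}+1/k\to0.\]

\emph{Step 1: extension by zero.}
Let $Z=\{|x'|<\frac14,\ |t|<\frac14\}\subset B_{1/2}$ and $Z^\pm=Z\cap\R^n_\pm$. Define $\widehat w_k=\min(1,t/\delta_k)w_k$ in $Z^+$ and $\widehat w_k=0$ in~$Z^-$. Integrating along vertical segments gives
\[\delta_k^{-q}\int_{Z^+\cap\{t<\delta_k\}}|w_k|^q\le C\delta_k^{1-q}\|w_k(\,\cdot\,,0)\|^q_{L^q(\Delta_{1/2})}+C\int_{Z^+}|\nabla w_k|^q\le C.\]
So $\widehat w_k$ is bounded in $W^{1,q}(Z)$.

Write $G=G_P$. We claim that if $\varphi_k$ is bounded in $W^{1,q}(Z)$ and compactly supported in~$Z$, then
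\begin{equation}\label{eq:almost}
\int_ZG(\nabla\widehat w_k)=\int_{Z^+}G(\nabla\widehat w_k)\le\int_{Z^+}G(\nabla\widehat w_k+\nabla\varphi_k)+o(1).
\end{equation}
We have $(z_k,u_{z_k,r_k},A)\to P$, and so $\tau(z_k,r_k,A)\to0$ by admissibility. Hence \eqref{eq:freeze} and part (2) of Lemma~\ref{lem:G} give the inequality with $w_k$ in place of~$\widehat w_k$. Replacing $w_k$ by $\widehat w_k$ changes the integrands only where $t<\delta_k$. They are bounded in $L^{q/p}$, so the integrals change by $o(1)$. This proves~\eqref{eq:almost}.

\emph{Step 2: the energy of a boundary layer.}
Fix $\eta\in C_0^\infty(Z)$ with $\eta=1$ on $\{|x'|\le\frac18,\ |t|\le\frac18\}$. Let $h>0$ be small and fixed, and define on all of $Z$
\[v_k^\pm=\widehat w_k\circ\Phi_{\pm h\eta}^{-1}.\]
The differences $v_k^\pm-\widehat w_k$ are bounded in $W^{1,q}(Z)$ and supported in $\supp\eta$, so they may be used in~\eqref{eq:almost}. The restriction of $v_k^\pm$ to $Z^-$ vanishes outside $\supp\eta$. It therefore extends by zero to a test function for part (3) of Lemma~\ref{lem:G} in~$\R^n_-$. Adding the inequalities for $Z^+$ and for~$Z^-$, we obtain for each sign
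\[\int_ZG(\nabla v_k^\pm)\ge\int_ZG(\nabla\widehat w_k)+\lambda\int_{Z^-}V(\nabla v_k^\pm)-o(1).\]
On the other hand, Lemma~\ref{lem:deform} gives
\[\int_ZG(\nabla v_k^\pm)\le\int_ZG(\nabla\widehat w_k)\pm h\int_ZT_G(\nabla\widehat w_k)\cdot\nabla\eta+Ch^2,\]
with $C$ independent of $h$ and~$k$. When we sum over the two signs the terms linear in $h$ cancel. Since $V\ge0$, we are left with
\[\lambda\int_{Z^-}V(\nabla v_k^+)\le Ch^2+o(1).\]
On the layer $\Delta_{1/8}\times(0,h)$ the map $\Phi_{h\eta}$ is the translation by $-he$, and it carries the layer into~$Z^-$. Returning from $\widehat w_k$ to $w_k$ as in Step~1, we conclude that
\begin{equation}\label{eq:layer}
\limsup_{k\to\infty}\int_{\Delta_{1/8}\times(0,h)}V(\nabla w_k)\le Ch^2.
\end{equation}

\emph{Step 3: a half-ball with small excess.}
The layer contains at least $C^{-1}h^{1-n}$ disjoint half-balls of radius $h$ centered on~$\Delta_{1/8}$. By \eqref{eq:layer}, for each large $k$ one of them, say $D_h(x_k)$, satisfies
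\[\fint_{D_{hr_k}(z_k+r_kx_k)}V(\nabla u-A)=\fint_{D_h(x_k)}V(\nabla w_k)\le Ch,\]
with $C$ independent of $h$ and~$k$. Let $\eps_*$ be the constant of Theorem~\ref{thm:small} for the triple~$P$, and choose $h$ so that $Ch\le\eps_*/2$. As $k\to\infty$, the centers $z_k+r_kx_k$ tend to~$z$. The mean of $u$ over $D_{hr_k}(z_k+r_kx_k)$ is within $C_hr_k$ of~$y_k$, and so tends to~$y$. By Theorem~\ref{thm:small}, every point of $\Delta_{hr_k/4}(z_k+r_kx_k)$ is regular when $k$ is large.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}
Countably many of the charts of Section~\ref{sec:flat} cover~$\Gamma$, and finitely many cover any compact subset. It is thus enough to prove the three theorems in one chart, where we again write $\Sigma$ for the singular set.

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
By Theorem~\ref{thm:rellich}, $u_0\in W^{1,p}_{loc}(\Delta_R)$. Sobolev functions are differentiable in the $L^1$ sense almost everywhere \cite[Theorem~3.4.2]{Zie89}. That is, for almost every $z\in\Delta_R$,
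\begin{equation}\label{eq:diff}
\int_{\Delta_1}\Bigl|\frac{u_0(z+rx')-u_0(z)}r-\nabla u_0(z)x'\Bigr|\,dx'\to0\quad\text{as }r\to0.
\end{equation}
Discard the points at which \eqref{eq:liminf} or \eqref{eq:diff} fails, and also the points of $\Sigma$ at which $\Sigma$ does not have density one in~$\R^{n-1}$. The discarded set is null.

Let $z$ be a remaining point, and suppose that $A$ extends $\nabla u_0(z)$ and that $(z,u_0(z),A)$ is admissible and stable. Choose $r_k\to0$ along which the averages in \eqref{eq:liminf} are bounded. Theorem~\ref{thm:affine} applies with $z_k=z$ and $y_k=u_0(z)$. It shows that $\Sigma$ does not have density one at~$z$. Hence $z\notin\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z\in\Delta_R$, $y\in\R^N$ and $A'\in\R^{N\times(n-1)}$. By coercivity, $f(z,y,\,\cdot\,)$ attains its minimum over the matrices whose first $n-1$ columns are~$A'$. A minimizing matrix $A$ satisfies $f_\xi(z,y,A)e=0$. Thus every $A'$ has an admissible extension. This extension is stable by hypothesis, and Theorem~\ref{thm:pointwise} applies.
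\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
As in \cite{KM07}, we prove that the singular set is porous. Let $K\subset\Delta_R$ be compact. We claim that there is a $c>0$ such that, if $z\in K$ and $0<r<c$, then $\Delta_r(z)$ contains a ball of radius $cr$ disjoint from~$\Sigma$.

If not, there are $z_k\in K$ and $r_k<1/k$ such that every ball of radius $r_k/k$ in $\Delta_{r_k}(z_k)$ meets~$\Sigma$. Along a subsequence, $z_k\to z$, and the maps $U_k(x')=r_k^{-1}(u_0(z_k+r_kx')-u_0(z_k))$ converge uniformly on $\Delta_1$ to a Lipschitz map~$U$. Let $a\in\Delta_{1/2}$ be a point at which $U$ is differentiable. Extend $\nabla U(a)$ to a matrix $A$ such that $(z,u_0(z),A)$ is admissible, and therefore stable.

Choose $s_k\to0$ so slowly that $ks_k\to\infty$ and $\|U_k-U\|_{L^\infty}/s_k\to0$. The hypotheses of Theorem~\ref{thm:affine} then hold for the centers $z_k+r_ka$, the radii $s_kr_k$ and the values $y_k=u_0(z_k+r_ka)$. So for some $c'>0$ and all large~$k$, the set $\Delta_{r_k}(z_k)$ contains a ball of regular points of radius $c's_kr_k>r_k/k$. This contradiction proves the claim.

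By the claim, there is an integer $m$ such that, when a sufficiently small cube in $\R^{n-1}$ is divided into $m^{n-1}$ equal subcubes, one of them misses $\Sigma\cap K$. (If the middle third of the cube meets~$K$, apply the claim there; otherwise this is clear.) Iterating the subdivision shows that $\Sigma\cap K$ has dimension at most $\log(m^{n-1}-1)/\log m<n-1$.
\end{proof}

For the corollaries we return to the original coordinates.

\begin{proof}[Proof of Corollary~\ref{cor:isotropic}]
Let $x\in\Gamma$, $y\in\R^N$, $\nu=\nu(x)$ and $Q=I-2\nu\otimes\nu$. Any linear map on the tangent plane has an extension $A$ with $A\nu=0$, that is, with $AQ=A$. The function $b\mapsto F(x,y,A+b\otimes\nu)$ is even, so $(x,y,A)$ is admissible. In particular, the linear term in \eqref{eq:BM} has integral zero.

Given $\varphi\in C_0^\infty(\R^n)$, let $\psi(z)=\varphi(z)$ if $z\cdot\nu\le0$ and $\psi(z)=\varphi(Qz)$ otherwise. Then $\psi$ is Lipschitz and compactly supported. Since $F(x,y,A+\xi Q)=F(x,y,A+\xi)$, the two sides of the strong quasiconvexity inequality for $\psi$ are twice the two sides of \eqref{eq:BM} for~$\varphi$. So $(x,y,A)$ is stable, and Theorem~\ref{thm:pointwise} applies.
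\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:elastic}]
We use the rigidity estimate of \cite[Theorem~3.1]{FJM02} and its $L^s$ version \cite[Section~2.4]{CS06}. It states that if $D$ is a bounded Lipschitz domain, $1<s<\infty$ and $v\in W^{1,s}(D;\R^n)$, then for some $Q'\in SO(n)$
\[\int_D|\nabla v-Q'|^s\le C(D,s)\int_D\dist(\nabla v,SO(n))^s.\]
Let $\nu$ be a unit vector, $D=B_1\cap\{z\cdot\nu<0\}$, $Q\in SO(n)$ and $\varphi\in C_0^\infty(B_{1/2})$. Apply the estimate to $v(z)=Qz+\varphi(z)$. As $\nabla v=Q$ on $D\setminus B_{1/2}$, the left side controls $|Q-Q'|^s$, and so we may take $Q'=Q$.

Our hypotheses imply that $W\ge c\,(\dist(\,\cdot\,,SO(n))^2+\dist(\,\cdot\,,SO(n))^p)$, with a smaller~$c$. Taking $s=2$ and $s=p$, we obtain $\int_DV(\nabla\varphi)\le C\int_DW(Q+\nabla\varphi)$. Since $W(Q)=0$ and $W'(Q)=0$, scaling shows that \eqref{eq:BM} holds for $A=Q$, with $\lambda$ independent of $Q$ and~$\nu$. By part (2) of Lemma~\ref{lem:G}, applied to~$W$, and by compactness of $SO(n)$, there is a neighborhood of $SO(n)$ in which every matrix satisfies \eqref{eq:BM} for every~$\nu$.

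Suppose now that $\nabla_\Gamma u(x)$ is within $\delta\le1$ of a linear isometry. That isometry extends to an element of $SO(n)$. Let $A$ minimize $W$ among all extensions of $\nabla_\Gamma u(x)$. Then $(x,u(x),A)$ is admissible and $c\dist(A,SO(n))^2\le W(A)\le C\delta^2$. If $\delta$ is small, this triple is stable, and the conclusion follows from Theorem~\ref{thm:pointwise}.
\end{proof}

\begin{thebibliography}{DKMS26}

\bibitem[ADN64]{ADN64} S.~Agmon, A.~Douglis, and L.~Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. II}, Comm. Pure Appl. Math. \textbf{17} (1964), 35--92.

\bibitem[AF87]{AF87} E.~Acerbi and N.~Fusco, \emph{A regularity theorem for minimizers of quasiconvex integrals}, Arch. Rational Mech. Anal. \textbf{99} (1987), 261--281.

\bibitem[AF89]{AF89} E.~Acerbi and N.~Fusco, \emph{Local regularity for minimizers of non convex integrals}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{16} (1989), 603--636.

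\bibitem[Bec11]{Bec11} L.~Beck, \emph{Boundary regularity results for variational integrals}, Q. J. Math. \textbf{62} (2011), 791--824.

\bibitem[BHM18]{BHM18} A.~Barton, S.~Hofmann, and S.~Mayboroda, \emph{The Neumann problem for higher order elliptic equations with symmetric coefficients}, Math. Ann. \textbf{371} (2018), 297--336.

\bibitem[BM84]{BM84} J.~M. Ball and J.~E. Marsden, \emph{Quasiconvexity at the boundary, positivity of the second variation and elastic stability}, Arch. Rational Mech. Anal. \textbf{86} (1984), 251--277.

\bibitem[Cam17]{Cam17} J.~Campos Cordero, \emph{Boundary regularity and sufficient conditions for strong local minimizers}, J. Funct. Anal. \textbf{272} (2017), 4513--4587.

\bibitem[CFM98]{CFM98} M.~Carozza, N.~Fusco, and G.~Mingione, \emph{Partial regularity of minimizers of quasiconvex integrals with subquadratic growth}, Ann. Mat. Pura Appl. (4) \textbf{175} (1998), 141--164.

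\bibitem[CS06]{CS06} S.~Conti and B.~Schweizer, \emph{Rigidity and gamma convergence for solid-solid phase transitions with $SO(2)$ invariance}, Comm. Pure Appl. Math. \textbf{59} (2006), 830--868.

\bibitem[DKM07]{DKM07} F.~Duzaar, J.~Kristensen, and G.~Mingione, \emph{The existence of regular boundary points for non-linear elliptic systems}, J. Reine Angew. Math. \textbf{602} (2007), 17--58.

\bibitem[DKMS26]{DKMS26} C.~De Filippis, J.~Kristensen, G.~Mingione, and A.~Strong, \emph{The singular set of minima of multiple integrals}, arXiv:2609.11546.

\bibitem[Eva86]{Eva86} L.~C. Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{95} (1986), 227--252.

\bibitem[FJM02]{FJM02} G.~Friesecke, R.~D. James, and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

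\bibitem[GG84]{GG84} M.~Giaquinta and E.~Giusti, \emph{Quasi-minima}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984), 79--107.

\bibitem[Giu03]{Giu03} E.~Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem[GM86]{GM86} M.~Giaquinta and G.~Modica, \emph{Partial regularity of minimizers of quasiconvex integrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{3} (1986), 185--208.

\bibitem[GrM09]{GrM09} Y.~Grabovsky and T.~Mengesha, \emph{Sufficient conditions for strong local minima: the case of $C^1$ extremals}, Trans. Amer. Math. Soc. \textbf{361} (2009), 1495--1541.

\bibitem[GT26]{GT26} A.~Guerra and R.~Tione, \emph{A singular minimizer of a smooth strongly polyconvex functional in two dimensions}, arXiv:2609.32404.

\bibitem[IK23]{IK23} C.~Irving and L.~Koch, \emph{Boundary regularity results for minimisers of convex functionals with $(p,q)$-growth}, arXiv:2212.14723.

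\bibitem[JK81]{JK81} D.~S. Jerison and C.~E. Kenig, \emph{The Neumann problem on Lipschitz domains}, Bull. Amer. Math. Soc. (N.S.) \textbf{4} (1981), 203--207.

\bibitem[JM83]{JM83} J.~Jost and M.~Meier, \emph{Boundary regularity for minima of certain quadratic functionals}, Math. Ann. \textbf{262} (1983), 549--561.

\bibitem[KM07]{KM07} J.~Kristensen and G.~Mingione, \emph{The singular set of Lipschitzian minima of multiple integrals}, Arch. Ration. Mech. Anal. \textbf{184} (2007), 341--369.

\bibitem[KM10]{KM10} J.~Kristensen and G.~Mingione, \emph{Boundary regularity in variational problems}, Arch. Ration. Mech. Anal. \textbf{198} (2010), 369--455.

\bibitem[Kro05]{Kro05} M.~Kronz, \emph{Boundary regularity for almost minimizers of quasiconvex variational problems}, NoDEA Nonlinear Differential Equations Appl. \textbf{12} (2005), 351--382.

\bibitem[KS84]{KS84} R.~J. Knops and C.~A. Stuart, \emph{Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity}, Arch. Rational Mech. Anal. \textbf{86} (1984), 233--249.

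\bibitem[OSS21]{OSS21} J.~Ok, G.~Scilla, and B.~Stroffolini, \emph{Boundary partial regularity for minimizers of discontinuous quasiconvex integrals with general growth}, arXiv:2108.11796.

\bibitem[Sav98]{Sav98} G.~Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. \textbf{152} (1998), 176--201.

\bibitem[Tah03]{Tah03} A.~Taheri, \emph{Quasiconvexity and uniqueness of stationary points in the multi-dimensional calculus of variations}, Proc. Amer. Math. Soc. \textbf{131} (2003), 3101--3107.

\bibitem[Zie89]{Zie89} W.~P. Ziemer, \emph{Weakly differentiable functions}, Graduate Texts in Mathematics, vol.~120, Springer, 1989.

\end{thebibliography}

\end{document}
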